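# The two-point function of high-dimensional percolation on both sides of the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hara and Slade found the joint asymptotics, in the frequency $k$ and the magnetic field $h$, of the two-point function of high-dimensional percolation at $p=p_c$. We extend their theorem to a joint asymptotic formula in $(p,h,k)$, valid above as well as below $p_c$ and down to $h=0$. The main step is a tail bound for finite clusters in the slightly supercritical phase. We deduce that the supercritical susceptibility, gap and second-moment correlation length exponents are $1$, $2$ and $1/2$, with the same amplitudes as below $p_c$. We also obtain $\theta(p)\sim\mathrm{const}\,(p-p_c)$, the mean-field equation of state, and an infrared bound above $p_c$.

## 1. Introduction

Consider bond percolation on $\mathbb Z^d$, either nearest-neighbour or spread-out ($x\sim y$ if $0<\|x-y\|_\infty\le L$). Let $K_x$ be the vertex set of the cluster of $x$. Write $K=K_0$ and $\varepsilon=p-p_c$. For $h\ge0$ put

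$$\tau_{p,h}(x)=E_p\big[e^{-h|K|};\,x\in K,\,|K|<\infty\big],\qquad \hat\tau_{p,h}(k)=\sum_x\tau_{p,h}(x)e^{ik\cdot x},$$

$$m_s(p,h)=E_p\big[|K|^se^{-h|K|};\,|K|<\infty\big],\qquad M(p,h)=1-m_0(p,h).$$

Thus $\theta(p)=M(p,0)$ is the percolation probability and $\chi^f(p)=m_1(p,0)$ is the truncated susceptibility. For $k\neq0$, $\hat\tau_{p_c,0}(k)$ means the limit as $h\downarrow0$.

Let $G(x)=P_{p_c}(0\leftrightarrow x)$ and $\langle x\rangle=1\vee|x|$. We use two hypotheses.

* **(HS)** The model is nearest-neighbour with $d$ sufficiently large, or spread-out with $d>6$ and $L$ sufficiently large.
* **(G)** $d>6$ and $G(x)\asymp\langle x\rangle^{2-d}$.

Hypothesis (G) holds under (HS), and for the nearest-neighbour model when $d\ge11$ [HHS, Ha, FH].

### Previous results

**At $p_c$.** Hara and Slade [HS, Theorem 1.1] proved under (HS) that there are $C_*,D_*>0$ such that

$$\hat\tau_{p_c,h}(k)=\frac{C_*[1+o(1)]}{D_*^2|k|^2+\sqrt{8h}}\qquad\text{as }(h,k)\to(0,0).\tag{1.1}$$

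In particular $M(p_c,h)\sim\frac14C_*\sqrt{8h}$. They treated complex $h$ for very large $d$ in [HS2]. The asymptotics of all critical multipoint functions were found recently [CCHS, BH], and Blanc-Renaudie and Hutchcroft [BH] proved that the critical cluster has a super-Brownian scaling limit.

**Below $p_c$.** The susceptibility has exact first-order asymptotics [BN]. Blanc-Renaudie [B] added error terms, the asymptotics of the second-moment correlation length, and a local limit theorem for the two-point function. See also [HMS, LS].

**Above $p_c$.** It is known that $\theta(p)\asymp\varepsilon$ [BA]. The stretched-exponential decay of the size of finite clusters is understood for fixed $p>p_c$; see [DERST] and its references. Hutchcroft [Hu] obtained sharp near-critical bounds on nonamenable graphs, under an $L^2$-boundedness condition that fails on $\mathbb Z^d$. Gu, Hutchcroft and Li [GHL] recently found the orders of the diffusivity and the time constant of the infinite cluster in high dimensions. They note that understanding large finite clusters in this regime remains open. To my knowledge, even the bound $\chi^f(p)\le C/\varepsilon$ was not known on high-dimensional $\mathbb Z^d$.

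### New results

Throughout, $\varepsilon_0>0$ is a small constant depending on the lattice.

**Theorem 1.** *Assume (HS). There is $B_*>0$ such that*

$$\hat\tau_{p,h}(k)=\frac{C_*[1+o(1)]}{D_*^2|k|^2+\sqrt{B_*^2(p-p_c)^2+8h}}\tag{1.2}$$

*as $(p,h,k)\to(p_c,0,0)$ in any manner, with $h\ge0$ and $p-p_c$ of either sign. Moreover, for $|\varepsilon|\le\varepsilon_0$, $h\ge0$ and $k\in[-\pi,\pi]^d$,*

$$0\le\hat\tau_{p,h}(k)\le \frac{C}{|k|^2+|\varepsilon|+\sqrt h}.\tag{1.3}$$

The case $p=p_c$ is (1.1), which we use as an input.

**Corollary 2.** *Assume (HS). As $p\to p_c$ from either side, for every integer $s\ge1$,*

$$E_p\big[|K|^s;|K|<\infty\big]\sim \frac{4^{s-1}(2s-3)!!\,C_*}{(B_*|\varepsilon|)^{2s-1}},\qquad \frac{\sum_x|x|^2\tau_{p,0}(x)}{\chi^f(p)}\sim\frac{2dD_*^2}{B_*|\varepsilon|}.$$

*In particular $\chi^f(p_c+\varepsilon)/\chi^f(p_c-\varepsilon)\to1$. Also $\theta(p)\sim\frac12C_*B_*\varepsilon$ as $p\downarrow p_c$, and*

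$$M(p,h)\sim\tfrac14C_*\Big(B_*\varepsilon+\sqrt{B_*^2\varepsilon^2+8h}\Big)\qquad\text{as }(p,h)\to(p_c,0),\ h>0.$$

The central estimate needs only (G).

**Theorem 3.** *Assume (G). For every $a>0$, all $|\varepsilon|\le\varepsilon_0$ and all $n\ge1$,*

$$P_p(n\le|K|<\infty)\le C_a\,n^{-1/2}(1+\varepsilon^2n)^{-a}.\tag{1.4}$$

*For every real $s\ge1$ and $0<|\varepsilon|\le\varepsilon_0$, we have $m_s(p,0)\asymp|\varepsilon|^{1-2s}$, with constants depending on $s$.*

Theorem 3 is classical for $p\le p_c$. We do not obtain the optimal decay in $\varepsilon^2n$, nor the exponential decay rate of $\tau_{p,0}(x)$ above $p_c$.

### Method and credit

Section 3 proves Theorem 3. It uses the splitting of Russo's formula due to Hermon and Hutchcroft [HH], and a capacity version of an argument from [Hu]. The exploration martingale goes back to [AKN]. The new ingredients are a bound on pivotal edges that is valid on every subgraph, and an energy estimate for finite clusters that replaces nonamenability.

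Section 4 controls high frequencies. Sections 5 and 6 derive differential equations for scaling limits below $p_c$ and continue them analytically across $p_c$. The equation for $M$ is the equality form of an inequality of Aizenman and Barsky [AB]. Asymptotic differential equations were used for long-range models in [Hu2]. Results related to Section 5 appear in [HJ, BN, BH].

## 2. Preliminaries

Let $\Omega$ be the vertex degree. Constants depend on the lattice and on their subscripts. Unless stated otherwise, $|\varepsilon|\le\varepsilon_0$. Expressions containing a factor $e^{-h|K|}$ are zero when $K$ is infinite.

For $q\le p_c$ write $\tau_q=\tau_{q,0}$ and $\chi(q)=E_q|K|$. Percolation on a subgraph $H$ is denoted by $P^H_p$. The cluster of $v$ in $\mathbb Z^d\setminus A$ is denoted by $K_v^A$; it is empty if $v\in A$. The *ghost set* $\mathcal G$ contains each vertex independently with probability $1-e^{-h}$, so that $M(p,h)=P(0\leftrightarrow\mathcal G)$ for $h>0$.

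We assume (G) throughout. It gives $G*G(x)\le C\langle x\rangle^{4-d}$ and $\nabla:=\|G*G*G\|_\infty<\infty$. Besides the BK inequality and its extension to arbitrary events by Reimer [R], we use the following facts.

* **(F1)** [AN, AB, BA] $\chi(q)\asymp(p_c-q)^{-1}$ for $q<p_c$, and $M(p_c,h)\asymp\sqrt h$ for $h\le1$. In particular, critical clusters are finite.
* **(F2)** [KN] Let $\mathrm{Arm}_r(x)$ be the event that some vertex is at distance exactly $r$ from $x$ in the graph of open edges. Then $P^H_{p_c}(\mathrm{Arm}_r(x))\le C/r$, uniformly over subgraphs $H$.
* **(F3)** [DT] For finite $S\ni x$, we have $p_c\sum_{a\in S,\,b\notin S,\,a\sim b}P_{p_c}(x\leftrightarrow a\text{ in }S)\ge1$.
* **(F4)** (Tree-graph inequality [AN].) $P_q(x_1,\dots,x_m\in K)$ is at most a sum over the $(2m-3)!!$ trees with leaves $0,x_1,\dots,x_m$ and internal degrees three. Each of the $2m-1$ edges carries a factor $\tau_q$, and internal vertices are summed over $\mathbb Z^d$. In particular $E_q|K|^m\le(2m)^m\chi(q)^{2m-1}$.
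* **(F5)** (Burkholder's inequality and the dual Doob inequality [Bu, Ga].) For martingale differences $d_i$ and $j\ge2$, $\|\sum d_i\|_j\le Cj\|(\sum|d_i|^2)^{1/2}\|_j$. For arbitrary $\zeta_i\ge0$ and $j\ge1$, $\|\sum E[\zeta_i\mid\mathcal F_{i-1}]\|_j\le j\|\sum\zeta_i\|_j$.

**Exploration.** Fix an enumeration of the edges. Explore $K$ by repeatedly querying the first unqueried edge that touches the known part of $K$. Let $e_1,e_2,\dots$ be the queried edges, $(\mathcal F_i)$ the filtration, and $N\le\Omega|K|$ the total number of queries. A history with $\alpha$ open and $\beta$ closed edges has probability $p^\alpha(1-p)^\beta$. The process

$$Z_i=\sum_{l\le i\wedge N}(\omega(e_l)-p)$$

is a martingale. Put $Z=Z_N$ when $K$ is finite.

**Russo's formula.** Let $\omega^e$ and $\omega_e$ be $\omega$ with $e$ opened and closed, respectively. If $F$ vanishes on infinite sets and decays exponentially in the size of finite sets, then

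$$\frac d{dp}E_pF(K)=\frac{E_p[F(K)Z]}{p(1-p)}=\sum_eE_p\big[F(K(\omega^e))-F(K(\omega_e))\big].\tag{2.1}$$

To see this, differentiate the probability of each cylinder event $\{K=A\}$. The terms arising from $A$ have total absolute value at most $C|A||F(A)|P_p(K=A)$, so they may be summed. The same formula holds on subgraphs.

**Re-rooting.** Suppose $\Phi(x,A)$ is invariant under simultaneous translations. In the nonnegative or absolutely convergent case, translation invariance gives

$$E_p\Big[\sum_{x\in K}\Phi(x,K);\,|K|<\infty\Big]=E_p\big[|K|\Phi(0,K);\,|K|<\infty\big].\tag{2.2}$$

## 3. Finite clusters above $p_c$

The proof compares two estimates of the number of closed edges joining a finite cluster of size $n$ to an infinite cluster. Russo's formula bounds it, on average, by about $\sqrt n$. Potential theory bounds it below by $c\varepsilon$ times the capacity of the cluster. We show that the capacity is large enough for these estimates to conflict when $n\gg\varepsilon^{-2}$.

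### 3.1 Pivotal edges

For $x\in K$, let $b(x)$ be the number of open edges pivotal for $0\leftrightarrow x$. For finite $K$ put $\bar b=|K|^{-1}\sum_{x\in K}b(x)$.

**Lemma 4.** *There is $c_0\in(0,1]$ such that, for $0<h\le1$,*

$$M(p,h)\le C(\sqrt h+|\varepsilon|),\qquad E_p\sum_{x\in K}e^{c_0\sqrt h\,b(x)-h|K|}\le\frac{2M(p,h)}h.$$

*Proof.* Let $H$ be a subgraph and $v\in H$. Put $M_v^H=P_p^H(v\leftrightarrow\mathcal G)$, and let $\mathcal N_v$ be the number of open edges pivotal for this event.

Explore the cluster of $v$, checking each discovered vertex for membership in $\mathcal G$. Stop, after $T$ queries, when a ghost vertex is found or the cluster is exhausted. The expected number of vertices checked is $M_v^H/(1-e^{-h})$, so $ET\le CM_v^H/h$. Also $T$ has an exponential tail, uniformly in $p$. Differentiating the probabilities of the successful histories gives

$$p(1-p)\,\partial_pM_v^H=E[Z_T;v\leftrightarrow\mathcal G]\le(M_v^H\,ET)^{1/2}.$$

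Hence, for some $C_0\ge1$,

$$E^H_p\mathcal N_v=p\,\partial_pM_v^H\le C_0h^{-1/2}M_v^H.\tag{3.1}$$

Integrating (3.1) on the full lattice and using (F1) gives $M(p,h\vee\varepsilon^2)\le C\sqrt{h\vee\varepsilon^2}$. This proves the first claim.

We next show, by induction on $j$ and for all $H$ and $v$, that

$$E_p^H\Big[\binom{\mathcal N_v}{j};\,v\leftrightarrow\mathcal G\Big]\le(C_0h^{-1/2})^jM_v^H.\tag{3.2}$$

The case $j=0$ is trivial. The open pivotal edges are linearly ordered and directed from $v$ to $\mathcal G$. Classify their $j$-subsets by the first edge $(a,a')$, and let $\tilde K$ be the cluster of $v$ with this edge closed.

The edge $(a,a')$ is open and pivotal exactly when it is open, $a\in\tilde K$, $\tilde K\cap\mathcal G=\emptyset$, and $a'\leftrightarrow\mathcal G$ in $H\setminus\tilde K$. The later pivotal edges are exactly those of this last connection. Condition on $\tilde K$ and apply the inductive hypothesis in $H\setminus\tilde K$. This bounds the left side of (3.2) by $(C_0h^{-1/2})^{j-1}E_p^H\mathcal N_v$, and (3.1) completes the induction.

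By (3.2) and the binomial theorem,

$$E_p\big[(1+\sqrt h/(2C_0))^{\mathcal N_0};\,0\leftrightarrow\mathcal G\big]\le2M(p,h).$$

Restrict this expectation to the disjoint events $K\cap\mathcal G=\{x\}$. On such an event $\mathcal N_0=b(x)$. Given the edges, and provided $x\in K$, it has probability $(e^h-1)e^{-h|K|}\ge he^{-h|K|}$. The second claim follows with $c_0=1/(4C_0)$. ∎

Taking $h=1/n$ gives, for $n\ge1$,

$$nP_p(|K|\ge n)\le E_p[|K|\wedge n]\le C(\sqrt n+|\varepsilon|n).\tag{3.3}$$

After enlarging $C$, this holds for all $p\in[0,1]$.

For the rest of this section, $0<\varepsilon\le\varepsilon_0$, $h>0$, and $m_s=m_s(p,h)$, except where indicated.

**Lemma 5.** *For integers $s\ge2$ and $0<\delta\le\varepsilon$,*

$$E_p\big[|K|^{s-1}e^{-h|K|}(\bar b+|Z|)\big]\le2\delta m_s+C_s\varepsilon\delta^{1-2s}.$$

*Proof.* The terms with $b(x)\le\delta|K|$ contribute at most $\delta m_s$. So does the part with $|Z|\le\delta|K|$.

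Suppose $b=b(x)>\delta|K|$, and put $h'=(c_0\delta/2)^2$. Then $c_0\sqrt{h'}\,b-h'|K|\ge c_0^2\delta b/4$. Therefore

$$|K|^{s-2}b\le\delta^{3-2s}(\delta b)^{s-1}\le C_s\delta^{3-2s}e^{c_0\sqrt{h'}\,b-h'|K|}.$$

By Lemma 4, these terms contribute at most $C_s\varepsilon\delta^{1-2s}$.

Put $n_0=\delta^{-2}$. For $n\ge n_0$ and $j\ge2$, (F5) and (3.3) give

$$E_p[|Z|^j;|K|\le n]\le C_jE_p[(N\wedge\Omega n)^{j/2}]\le C_j\varepsilon n^{j/2}.$$

By Cauchy–Schwarz and (3.3), $E_p[|K|^{s-1}|Z|;|K|\le n_0]\le C\varepsilon n_0^{s-1/2}=C\varepsilon\delta^{1-2s}$. For $n=2^in_0$ with $i\ge1$, take $j=2s+2$ to get

$$E_p\big[|K|^{s-1}|Z|;\ |Z|>\delta|K|,\ n/2<|K|\le n\big]\le C_s\,n^{s-1}(\delta n)^{1-j}\,\varepsilon n^{j/2}=\frac{C_s\varepsilon\delta^{-1-2s}}n.$$

Summing over $i$ finishes the proof. ∎

### 3.2 Escape from a finite set

For finite nonempty $A$ define

$$\Psi(A)=\sum_{u\in A,\,v\sim u}P_p(|K_v^A|=\infty),\qquad\mathcal E(A)=\sum_{x,y\in A}\langle x-y\rangle^{2-d}.$$

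**Lemma 6.** $\Psi(A)\ge c\,\varepsilon|A|^2/\mathcal E(A)$.

*Proof.* Let $g$ be the Green function of simple random walk and $e_A$ the equilibrium measure of $A$, so that $g*e_A=1$ on $A$. Cauchy–Schwarz for the positive definite kernel $g$ gives $|A|^2\le C\mathcal E(A)e_A(A)$. Since $G\le Cg$, a constant multiple $\mu$ of $e_A$ satisfies

$$G*\mu\le1\text{ on }A,\qquad\mu(A)\ge c|A|^2/\mathcal E(A).$$

Let $\Lambda\supset A$ be a finite box. Put $S=\{v:K_v^A\subset\Lambda\}$, so that $A\subset S\subset\Lambda$, and

$$\phi(q)=\sum_{u\in A,\,v\sim u}P_q(v\notin S).$$

The event $\{S=U\}$ does not depend on the edges inside $U$. A closed edge is pivotal for $\{v\notin S\}$ exactly when it can be oriented as $(a,b)$ with $b\notin S$ and $v\leftrightarrow a$ in $S\setminus A$. Write $\partial U$ for the set of directed edges leaving $U$. Russo's formula gives

$$(1-q)\phi'(q)=\sum_UP_q(S=U)\sum_{(a,b)\in\partial U}\ \sum_{u\in A,\,v\sim u}P_q(v\leftrightarrow a\text{ in }U\setminus A).$$

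Let $q\ge p_c$ and $x\in A\subset U$. Apply (F3) to $U$. When $a\notin A$, cut the path from $x$ to $a$ at its last visit to $A$ and use BK. This gives

$$1\le\sum_{(a,b)\in\partial U}\Big[\mathbf 1_{a\in A}\,G(a-x)+\sum_{u\in A,\,v\sim u}G(u-x)P_q(v\leftrightarrow a\text{ in }U\setminus A)\Big].$$

Sum against $\mu(x)$ and average over $U$ with weights $P_q(S=U)$. We obtain $\mu(A)\le\phi(q)+\phi'(q)$. Since $\phi$ is increasing, integration over $[p_c,p]$ gives $\varepsilon\mu(A)\le2\phi(p)$. Finally, $\phi(p)\to\Psi(A)$ as $\Lambda\uparrow\mathbb Z^d$. ∎

### 3.3 The energy of a finite cluster

**Lemma 7.** *Let $s\ge1$ be an integer and put $\bar m=m_s+\varepsilon^{1-2s}$. For $R\ge1$,*

$$\sum_{|y|\le R}\langle y\rangle^{2-d}E_p\big[|K|^se^{-h|K|};\,y\in K\big]\le C_s(1+\varepsilon R^2)\,\bar m.$$

*Proof.* We condition on the cluster of the ghost set, as in [AB] and [HS, §4.1]. Let $H$ be the subgraph induced by the vertices not connected to $\mathcal G$. Exploring outward from $\mathcal G$ determines $H$ without querying any edge of $H$. Hence, given $H$, its edges have law $P_p^H$. Under $P^H_p$ we set $K_z=\emptyset$ for $z\notin H$. Then

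$$E_p[|K|^se^{-h|K|};y\in K]=E\,E_p^H[|K|^s;y\in K],$$

where the outer expectation is over $H$.

Put $\chi_a(z)=E_p^H|K_z|^a$ and $Y_z=\varepsilon^{-2s}+\varepsilon^{-1}\chi_s(z)$, so that $EY_z=\bar m/\varepsilon$. Let $n=Y_z^{1/s}\ge\varepsilon^{-2}$. Percolation on $H$ is dominated by percolation on $\mathbb Z^d$. So for $1\le a\le s$, (3.3) gives

$$\chi_a(z)\le n^{a-1}E_p[|K|\wedge n]+n^{a-s}\chi_s(z)\le C\varepsilon n^a=C\varepsilon Y_z^{a/s}.$$

By Hölder's inequality, for any vertices $z_i$ and positive integers $a_i$ with $a_1+\dots+a_j=s$,

$$E\prod_{i=1}^j\chi_{a_i}(z_i)\le C_s\varepsilon^{j-1}\bar m.\tag{3.4}$$

Let $r=\lceil1/\varepsilon\rceil$. Let $\sigma(x)$ be the $P_p$-probability of an open path of length at most $2r$ from $0$ to $x$. Retaining each open edge with probability $q/p$ turns $P_p$ into $P_q$. A given path of length $\ell$ survives with probability $(q/p)^\ell$, and a surviving geodesic remains a geodesic. Taking $q=p_c-\varepsilon$ gives $\sigma\le C\tau_{p_c-\varepsilon}$. Taking $q=p_c$ lets us apply (F2). Thus

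$$\sigma\le CG,\qquad\|\sigma\|_1\le C/\varepsilon,\qquad P_p^H(\mathrm{Arm}_r(x))\le C\varepsilon.\tag{3.5}$$

View $|K|^s$ as the number of $s$-tuples of *marks* in $K$. Given the marks and $y\in K$, choose a shortest open path $\gamma$ from $0$ to $y$, and extend it to an open spanning tree of $K$.

*Case 1: $\gamma$ has length at most $2r$.* Deleting the edges of $\gamma$ splits the tree into one subtree for each vertex of $\gamma$. Let $z_1,\dots,z_j$ be, in order, the vertices of $\gamma$ whose subtrees contain marks, and let $a_i$ be the number of marks at $z_i$. These subtrees and the $j+1$ segments of $\gamma$ are edge-disjoint.

Fix the ordered partition of the $s$ labels. BK under $P_p^H$, summed over the positions of the marks, gives the bound

$$\sum_{z_1,\dots,z_j}\sigma(z_1)\sigma(z_2-z_1)\cdots\sigma(y-z_j)\prod_i\chi_{a_i}(z_i).$$

By (3.4), its average is at most $C_s\bar m\,\varepsilon^{j-1}\sigma^{*(j+1)}(y)$. By (3.5),

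$$\sum_y\langle y\rangle^{2-d}\sigma^{*(j+1)}(y)\le C\nabla\|\sigma\|_1^{j-1}\le C_s\varepsilon^{1-j}.$$

So Case 1 contributes at most $C_s\bar m$ in total.

*Case 2: $\gamma$ has length greater than $2r$.* Delete its $(r+1)$st edge. The tree splits into $T_0\ni0$ and $T_y\ni y$, which contain the first and the last $r$ edges of $\gamma$, respectively.

If $T_0$ contains $a$ marks with $0<a<s$, BK gives the bound $\binom sa\chi_a(0)\chi_{s-a}(y)$. By (3.4), its average is at most $C_s\varepsilon\bar m$.

Suppose all marks lie in $T_y$. The event $\mathrm{Arm}_r(0)$ is witnessed by the first $r$ edges of $\gamma$ together with the closed edges within lattice distance $r$ of $0$. This witness is disjoint from the open edges of $T_y$. Reimer's inequality and (3.5) give the bound $C\varepsilon\chi_s(y)$, whose average is $C\varepsilon m_s$. The case where all marks lie in $T_0$ is symmetric.

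Thus Case 2 contributes at most $C_s\varepsilon\bar m$ for each $y$. Since $\sum_{|y|\le R}\langle y\rangle^{2-d}\le CR^2$, the lemma follows. ∎

### 3.4 Proof of Theorem 3

If $\varepsilon^2n\le1$, then (1.4) follows from (3.3). If $\varepsilon<0$ and $\varepsilon^2n\ge1$, it follows from (F1), (F4) and Markov's inequality.

So let $\varepsilon>0$ and $\lambda=\varepsilon^2n\ge1$. Fix an integer $s\ge2$. Put $h=1/n$ and $F(A)=|A|^{s-1}e^{-h|A|}$.

Consider the right side of (2.1). The terms with $K(\omega^e)$ infinite sum to $-(1-p)^{-1}E_p[F(K)\Psi(K)]$. For finite $K$ we have

$$F(K)-F(K(\omega_e))\le(s-1)|K|^{s-2}e^{-h|K|}\,|K\setminus K(\omega_e)|,\qquad\sum_e|K\setminus K(\omega_e)|=|K|\bar b.$$

So the remaining terms sum to at most $(s-1)p^{-1}E_p[F(K)\bar b]$. By (2.1) and Lemma 5, for $0<\delta\le\varepsilon$,

$$E_p[F(K)\Psi(K)]\le C_sE_p[F(K)(\bar b+|Z|)]\le C_s\big(\delta m_s+\varepsilon\delta^{1-2s}\big).\tag{3.6}$$

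By (2.2), Lemma 7 and $d\ge7$,

$$E_p[F(K)\mathcal E(K)]=\sum_y\langle y\rangle^{2-d}E_p[|K|^se^{-h|K|};y\in K]\le C_s(1+\varepsilon R^2)\bar m+R^{-5}m_{s+1}.$$

Since $x^{s+1}e^{-x/n}\le C_s$ for $x\ge n^{5/4}$, we have $m_{s+1}\le n^{5/4}m_s+C_s\le C_sn^{5/4}\bar m$. Choose $R=\varepsilon^{-1/2}\lambda^{1/5}$. Then $\varepsilon R^2=\lambda^{2/5}$ and $R^{-5}n^{5/4}=\lambda^{1/4}$, so

$$E_p[F(K)\mathcal E(K)]\le C_s\lambda^{2/5}\bar m.$$

Suppose $m_s\ge\varepsilon^{1-2s}$, so that $\bar m\le2m_s$. Lemma 6 and Cauchy–Schwarz give

$$E_p[F(K)\Psi(K)]\ge c\varepsilon\,\frac{(E_p[F(K)|K|])^2}{E_p[F(K)\mathcal E(K)]}\ge c_s\varepsilon\lambda^{-2/5}m_s.$$

Insert this in (3.6) with $\delta=c_s'\varepsilon\lambda^{-2/5}$, where $c_s'$ is small enough to absorb the term $\delta m_s$. We get

$$m_s\le C_s\varepsilon^{1-2s}\lambda^{4s/5}.$$

This also holds when $m_s<\varepsilon^{1-2s}$. Therefore

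$$P_p(n\le|K|<2n)\le e^2n^{-s}m_s\le C_s\,\varepsilon\lambda^{-s/5}.$$

Since $s$ is arbitrary, summing over dyadic multiples of $n$ proves (1.4). The upper bounds on the moments follow from (1.4).

For the lower bounds, first note that $m_1(p,0)\ge c/|\varepsilon|$. For $\varepsilon<0$ this is (F1). For $\varepsilon>0$, (F1) and Lemma 4 give

$$h\,m_1(p,0)\ge M(p,h)-\theta(p)\ge c\sqrt h-C\varepsilon,$$

and we take $h$ to be a large multiple of $\varepsilon^2$. By (3.3), clusters smaller than $c'\varepsilon^{-2}$ contribute at most half of $m_1(p,0)$ when $c'$ is small. Hence $m_s(p,0)\ge c_s|\varepsilon|^{1-2s}$. ∎

## 4. High frequencies

From now on we assume (HS). Put $J(x)=p_c\mathbf 1_{x\sim0}$ and $\tilde\nabla=\|J*G*G*G\|_\infty$. We use two further facts.

* **(F6)** [HS90], [HS, §1.2 and §3.2] For $q<p_c$ we have $0\le\hat\tau_q(k)\le C|k|^{-2}$. Also $\nabla\to1$ and $\tilde\nabla\to0$ as $d\to\infty$ (nearest-neighbour) or $L\to\infty$ (spread-out). We may therefore assume $\nabla\tilde\nabla\le1/4$.
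* **(F7)** [HMS, Theorem 1.1] $\tau_{p_c-\delta}(x)\le C\langle x\rangle^{2-d}e^{-c\sqrt\delta|x|}$.

### 4.1 One step of the lace expansion

Let $q\le p_c$ and let $A$ be finite. Let $F'(v,x;A)$ be the event that $x\in K_v\setminus K_v^A$ and every directed pivotal edge $(u,w)$ for $v\leftrightarrow x$ has $u\in K_v^A$. For a directed edge $(u,w)$, let $\tilde K$ be the cluster of $v$ with this edge closed. Let $F''(v,u,w;A)$ be the event that $F'(v,u;A)$ occurs with this edge closed.

Cutting at the first pivotal edge $(u,w)$ with $u\notin K_v^A$ gives the disjoint union

$$\{x\in K_v\setminus K_v^A\}=F'(v,x;A)\ \sqcup\ \bigsqcup_{(u,w)}\Big(F''(v,u,w;A)\cap\{uw\text{ open},\ x\in K_w^{\tilde K}\}\Big).\tag{4.1}$$

On the $(u,w)$ event, $K_v=\tilde K\sqcup K_w^{\tilde K}$. Given $F''$ and $\tilde K=D$, the edge $uw$ and the cluster $K_w^D$ are independent and have their unconditional laws.

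Write $G_{xy}=G(y-x)$. The standard BK bounds are

$$P_q(F'(v,u;A)),\ P_q(F''(v,u,w;A))\le\sum_{a\in A}\sum_xG_{vx}G_{xa}G_{au}G_{xu},\tag{4.2}$$

$$P_q(F''(v,u,w;A),\,y\in\tilde K)\le\sum_{a\in A}\sum_{x,z}G_{xa}G_{au}G_{zy}\big(G_{vz}G_{zx}G_{xu}+G_{vx}G_{xz}G_{zu}\big).\tag{4.3}$$

These statements are the case $h=0$ of [HS, §2.2 and §3.2.2]. Define

$$(\mathcal L_q\psi)(v,A)=q\sum_{(u,w)}E_q\big[\psi(w,\tilde K);F''(v,u,w;A)\big],\qquad U_\Pi(v,A)=\sum_{a\in A}(G*\Pi)(a-v).$$

**Lemma 8.** *There are functions $\Pi_n\ge0$, $n\ge1$, with $\|\Pi_n\|_1\le C2^{-n}$, such that for all $q\le p_c$,*

$$\sum_xP_q(F'(v,x;A))\le U_{\Pi_1}(v,A),\qquad\mathcal L_q1\le U_{\Pi_1},\qquad\mathcal L_qU_{\Pi_n}\le U_{\Pi_{n+1}}.$$

*In particular $\mathcal L_q^n1(v,A)\le C|A|2^{-n}$.*

*Proof.* By (4.2), the first two bounds hold with $\Pi_1=(1+p_c\Omega)\,G\cdot(G*G)$, which is summable.

Given a summable $\Pi\ge0$, put $Q=J*G*\Pi*G$. By (4.3),

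$$\mathcal L_qU_\Pi(v,A)\le\sum_{a\in A}\sum_{x,z,u}G_{xa}G_{au}Q(z-u)\big(G_{vz}G_{zx}G_{xu}+G_{vx}G_{xz}G_{zu}\big).$$

The right side has the form $U_{\Pi'}(v,A)$. To compute $\|\Pi'\|_1$, remove the factor containing $v$, fix $u=0$, and sum over $a,x,z\in\mathbb Z^d$. In the first term, sum over $z$ first. In the second, sum over $a$ and $x$ first. Each term is at most $\nabla\|G*Q\|_\infty\le\nabla\tilde\nabla\|\Pi\|_1$. So $\|\Pi'\|_1\le\frac12\|\Pi\|_1$, and we take $\Pi_{n+1}=\Pi_n'$. ∎

### 4.2 Subcritical moments

For finite $A$ put $X_k(A)=\sum_{x\in A}e^{ik\cdot x}$.

**Lemma 9.** *Let $q=p_c-\delta$ with $0<\delta\le\varepsilon_0$. For integers $j\ge1$ and $0\ne k\in[-\pi,\pi]^d$,*

$$E_q\big(|k|^4|X_k(K)|^2\big)^j\le(Cj)^{Cj}\delta^{1-2j},\qquad E_q\Big(\sum_{x\in K}|x|^4\Big)^j\le(Cj)^{Cj}\delta^{1-4j}.$$

*Proof.* The function $\psi(v,A)=E_qX_k(K_v^A)$ is bounded by $\chi(q)$. By (4.1),

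$$\psi(v,A)=e^{ik\cdot v}\hat\tau_q(k)-\sum_xe^{ik\cdot x}P_q(F'(v,x;A))-\mathcal L_q\psi(v,A).$$

Iterate this identity, using Lemma 8 and (F6). With $\Pi=\sum_n\Pi_n\in\ell^1$, we get

$$|\psi|\le C|k|^{-2}(1+U_\Pi).\tag{4.4}$$

Consider the Doob martingale of $X=X_k(K)$ along the exploration. Write $e_i=(u_i,v_i)$, where $u_i$ is already known to lie in $K$. If $e_i$ is closed, opening it adds $K_{v_i}^K$ to the cluster. If it is open, then $\psi(v_i,K)=0$. The $i$th martingale difference is therefore

$$\frac{\omega(e_i)-q}{1-q}\;E_q\big[\mathbf 1_{i\le N}\,\psi(v_i,K)\,\big|\,\mathcal F_{i-1}\big].$$

Apply both parts of (F5), with conditional Jensen between them. Then apply Hölder's inequality and (2.2). This gives

$$E_q|X-E_qX|^{2j}\le(Cj)^{3j}E_q\Big(\sum_{u\in K,\,v\sim u}|\psi(v,K)|^2\Big)^j\le(Cj)^{3j}\max_{v\sim0}E_q\big[|K|^j|\psi(v,K)|^{2j}\big].$$

We have $|E_qX|\le C|k|^{-2}$ and $E_q|K|^j\le(Cj)^j\delta^{1-2j}$. By (4.4) and Jensen's inequality for the measure $\Pi/\|\Pi\|_1$, it remains to show that

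$$\sup_wE_q\Big[|K|^j\Big(\sum_{a\in K}G(a-w)\Big)^{2j}\Big]\le(Cj)^{3j}\delta^{1-2j}.\tag{4.5}$$

Use (F4) with $j$ leaves of weight $1$ and $2j$ leaves of weight $G(\cdot-w)$. Sum from the leaves towards the root $0$. Consider a subtree, including the edge above it, whose top endpoint is at $z$. Suppose it has $\ell$ leaves, of which $i$ have weight $1$. We claim that its value is at most

$$C^{2\ell-1}\langle z-w\rangle^{4-d}\ \text{ if }i=0,\qquad C^{2\ell-1}\delta^{1-2i}\ \text{ if }i\ge1.$$

This is clear for $\ell=1$. When two subtrees merge, both, one or neither of them has $i=0$. These three cases follow, respectively, from

$$G*\langle\cdot\rangle^{8-2d}\le C\langle\cdot\rangle^{4-d},\qquad\|G*\langle\cdot\rangle^{4-d}\|_\infty<\infty,\qquad\|\tau_q\|_1\le C/\delta.$$

There are at most $(6j)^{3j}$ trees, so (4.5) follows.

For the second assertion, use

$$\Big(\sum_{x\in K}|x|^4\Big)^j\le(Cj)^{4j}\delta^{-2j}|K|^{j-1}\sum_{x\in K}e^{c'\sqrt\delta|x|}.$$

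For small $c'$, (F7) gives $\sum_x\tau_q(x)e^{c'\sqrt\delta|x|}\le C/\delta$. Apply (F4), and distribute the exponential weight along the tree by the triangle inequality. ∎

### 4.3 Transfer across $p_c$

**Lemma 10.** *Let $Y\ge0$ be a function of $K$. Suppose $E_{p_c-\delta}Y^j\le(C_1j)^{C_1j}\delta^{1-aj}$ for all integers $j\ge1$ and all $0<\delta\le\varepsilon_0$. Then for $|\varepsilon|\le\varepsilon_0$ and $n\ge1$,*

$$E_p[Y;\,n\le|K|<2n]\le Cn^{(a-1)/2}(1+\varepsilon^2n)^{-2},$$

*where $C$ depends on $Y$ only through $a$ and $C_1$.*

*Proof.* Put $\mathcal A=\{n\le|K|<2n\}$, $\lambda=1+\varepsilon^2n$ and $q=p_c-\varepsilon_0n^{-1/2}$. Define

$$\zeta=\frac{p^2}q+\frac{(1-p)^2}{1-q}=1+\frac{(p-q)^2}{q(1-q)},\qquad p'=\frac{p^2}{q\zeta}.$$

Each exploration history $\mathfrak h$ of length $N$ satisfies $P_p(\mathfrak h)^2=\zeta^NP_q(\mathfrak h)P_{p'}(\mathfrak h)$. On $\mathcal A$ we have $\zeta^N\le e^{C\lambda}$. Also $|p'-p_c|\le C\sqrt{\lambda/n}$, so $P_{p'}(\mathcal A)\le C\sqrt{\lambda/n}$ by (3.3). By Cauchy–Schwarz,

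$$E_p[Y^j;\mathcal A]\le e^{C\lambda}\big(E_qY^{2j}\big)^{1/2}P_{p'}(\mathcal A)^{1/2}\le e^{C\lambda}(Cj)^{Cj}n^{(aj-1)/2}.$$

Take $j=\lceil\lambda\rceil+1\ge2$. Hölder's inequality gives

$$E_p[Y;\mathcal A]\le C\lambda^Cn^{(a-1)/2}\big(\sqrt n\,P_p(\mathcal A)\big)^{1-1/j}.$$

By Theorem 3, the last factor decays faster than every power of $\lambda$. ∎

Put $S_k=|X_k(K)|^2/|K|$, so that $0\le S_k\le|K|$. By (2.2),

$$\hat\tau_{p,h}(k)=E_p[S_ke^{-h|K|}].\tag{4.6}$$

At $(p,h)=(p_c,0)$ this follows by monotone convergence. Lemmas 9 and 10, summed over dyadic scales, give

$$E_p[S_k;\,n\le|K|<\infty]\le C|k|^{-4}n^{-1/2}\quad(n>0),\qquad\sum_x|x|^4\tau_{p,0}(x)\le C|\varepsilon|^{-3}.\tag{4.7}$$

**Proof of (1.3).** Positivity follows from (4.6). Theorem 3 gives $\hat\tau_{p,h}(k)\le m_1(p,h)\le C\min(|\varepsilon|^{-1},h^{-1/2})$. It also gives $E_p[|K|;|K|<n]\le C\sqrt n$. Combining this with (4.7) at $n=|k|^{-4}$ gives $\hat\tau_{p,h}(k)\le C|k|^{-2}$. ∎

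We will also need the estimate

$$0\le\hat\tau_{p,0}(k)-\hat\tau_{p,h}(k)\le\frac{C\sqrt h}{(|\varepsilon|+|k|^2)^2}.\tag{4.8}$$

By (4.6) and Theorem 3, the difference is at most $\sqrt h\,m_{3/2}(p,0)\le C\sqrt h\,\varepsilon^{-2}$. It also equals $\int_0^\infty he^{-hn}E_p[S_k;n\le|K|<\infty]\,dn$, which is at most $C\sqrt h\,|k|^{-4}$ by (4.7). This proves (4.8).

## 5. Two adjacent subcritical clusters

Fix $t<0$, let $\rho\to0$ along a sequence, and put $q=p_c+t\rho$. Then $\chi(q)\asymp1/\rho$. In this section constants may depend on $t$ and on the functions considered.

Call a family $f=f_\rho$ of complex functions on finite sets *admissible* if $f(\emptyset)=0$ and

$$|f(A)-f(B)|\le C\rho|A\triangle B|,\qquad\sup_{A\ne\emptyset}\frac{|f(A+v)-f(A)|}{|A|}=o(\rho)\quad\text{for each }v.$$

Write $E_qf=E_qf(K)$; this is $O(1)$.

We will use the following consequence of the finiteness of critical clusters. The joint law of the clusters of finitely many vertices, together with the states of the edges touching them, converges in total variation as $q\uparrow p_c$.

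**Lemma 11.** *Put $\beta=\sum_{n\ge0}(-\mathcal L_{p_c})^n1$. For admissible $f$, every $v$ and every finite $A$,*

$$E_qf(K_v^A)=\beta(v,A)\,E_qf+o(1).$$

*Moreover $0\le\beta\le1$.*

*Proof.* The functions $\psi_\rho(v,A)=E_qf(K_v^A)$ are uniformly bounded. Take any subsequence along which $\psi_\rho\to\psi$ pointwise and $E_qf\to f_0$. It suffices to show that $\psi=f_0\beta$. Admissibility gives $E_qf(K_v)\to f_0$ for every $v$.

Put $\varphi(D)=f(D)/|D|$, so that $|\varphi|\le C\rho$. For $B\subset D$ and $D\neq\emptyset$,

$$\big||B|\varphi(D)-f(B)\big|\le C\rho\min(|B|,|D\setminus B|).\tag{5.1}$$

Write

$$f(K_v)=|K_v^A|\,\varphi(K_v)+|K_v\setminus K_v^A|\,\varphi(K_v).\tag{5.2}$$

Every vertex of $K_v\setminus K_v^A$ is joined to $A$ by an open path avoiding $K_v^A$. So, given $K_v^A$, the size of $K_v\setminus K_v^A$ is stochastically dominated by the size $\xi$ of an independent critical cluster of $A$. Since $\xi<\infty$ almost surely and $\rho E_q[|K|\wedge m]\le\min(\rho m,C)$, dominated convergence gives $\rho E[|K|\wedge\xi]\to0$. By (5.1), the first term of (5.2) has expectation $\psi_\rho(v,A)+o(1)$.

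By (4.1) and Lemma 8, the second term has expectation $O(\rho|A|)+\mathcal L_q\Theta_\rho(v,A)$, where

$$\Theta_\rho(w,D)=E_q\big[|K_w^D|\,\varphi(D\cup K_w^D)\big].$$

The functions $\Theta_\rho$ are uniformly bounded. By (5.1), $\Theta_\rho(w,D)=\psi_\rho(w,D)+O(\rho|D|)$, so they converge pointwise to $\psi$. Each $(u,w)$ term of $\mathcal L_q\Theta_\rho$ therefore converges, and (4.2) gives a summable majorant.

Thus $f_0=\psi+\mathcal L_{p_c}\psi$. Since $\psi$ is bounded, iteration and Lemma 8 give $\psi=f_0\beta$.

Finally, the choice $f(A)=\rho|A|$ has $E_qf\ge c$, and it shows that $0\le\beta\le1$. ∎

**Lemma 12.** *For each $v\sim0$ there is $\kappa_v\in[0,1]$, depending only on the lattice and $v$, such that for all admissible $f$ and $g$,*

$$E_q[f(K_0)g(K_v);\,0\not\leftrightarrow v]=\kappa_v\,E_qf\,E_qg+o(1).$$

*Proof.* The left side equals $E_q[f(K)g^*(K)]$, where $g^*(A)=E_qg(K_v^A)$. Let $\Lambda_R$ be the box of radius $R$. By BK,

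$$|g^*(A)-g^*(A\cap\Lambda_R)|\le C\rho\,E_q|K_v^{A\cap\Lambda_R}\setminus K_v^A|\le C\rho\chi(q)\sum_{a\in A\setminus\Lambda_R}G(a-v).$$

By (F4), $E_q[|K|;a\in K]\le\chi(q)\,G*G(a)$. Replacing $g^*(K)$ by $g^*(K\cap\Lambda_R)$ therefore changes the expectation by at most

$$C\sum_{a\notin\Lambda_R}G*G(a)\,G(a-v).$$

This tends to $0$ as $R\to\infty$, uniformly in $\rho$.

For finite $A$, condition on $K(A)=\bigcup_{a\in A}K_a$ and apply Lemma 11. This gives

$$E_q[f(K);K\cap A=\emptyset]=E_{p_c}[\beta(0,K(A))]\,E_qf+o(1).$$

By inclusion–exclusion, there are numbers $\nu_R(D)$, independent of $f$, $t$ and the sequence, such that

$$E_q[f(K);K\cap\Lambda_R=D]=\nu_R(D)\,E_qf+o(1).$$

The choice $f(A)=\rho|A|$ shows that $\nu_R$ is a probability distribution. Applying Lemma 11 to $g$, we obtain

$$E_q[f(K)g^*(K\cap\Lambda_R)]=\kappa_{v,R}\,E_qf\,E_qg+o(1),\qquad\kappa_{v,R}=\sum_{D\subset\Lambda_R}\nu_R(D)\beta(v,D)\in[0,1].$$

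The lemma follows, with $\kappa_v$ any limit point of $\kappa_{v,R}$ as $R\to\infty$. ∎

Define

$$\kappa=\frac1{1-p_c}\sum_{v\sim0}\kappa_v,\qquad B_*=\kappa C_*.$$

## 6. The scaling function

**Proposition 13.** *Let $\rho\to0$ along a sequence, and let $k=k_\rho$ satisfy $|k|^2/\rho\to y\in[0,\infty)$. Put*

$$\mathcal M_\rho(t,\eta)=\rho^{-1}M(p_c+t\rho,\eta\rho^2),\qquad\mathcal T_\rho(t,\eta)=\rho\,\hat\tau_{p_c+t\rho,\,\eta\rho^2}(k),\qquad W=\sqrt{B_*^2t^2+8\eta}.$$

*Then, locally uniformly on $\mathbb R\times(0,\infty)$ and together with all derivatives,*

$$\mathcal M_\rho\to\frac{C_*}4(B_*t+W),\qquad\mathcal T_\rho\to\frac{C_*}{D_*^2y+W}.\tag{6.1}$$

*Moreover $B_*>0$.*

*Proof.* **Step 1: compactness.** Write $\hat\tau_{p,h}(k)$ as a sum over complete exploration histories. Also write

$$M(p,h)=(1-e^{-h})\sum_{n\ge1}e^{-h(n-1)}P_p(|K|\ge n),$$

with $P_p(|K|\ge n)$ a sum over histories stopped when the $n$th vertex is found. These series define both functions for complex parameters.

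A history with $n$ vertices has $\alpha+\beta\le\Omega n$ queries. For $z$ with real part $p$,

$$|z^\alpha(1-z)^\beta|\le p^\alpha(1-p)^\beta e^{C_2(\operatorname{Im}z)^2n}.$$

So if $2C_2(\operatorname{Im}z)^2<\operatorname{Re}h\le1$, both series converge locally uniformly. By (3.3),

$$|\hat\tau_{z,h}(k)|\le m_1(p,\tfrac12\operatorname{Re}h),\qquad|M(z,h)|\le C|h|\sum_{n\ge1}e^{-n\operatorname{Re}h/2}(n^{-1/2}+|p-p_c|).$$

By (1.3), the first bound is at most $C(\operatorname{Re}h)^{-1/2}$. Thus, for small $\rho$, the functions $\mathcal M_\rho$ and $\mathcal T_\rho$ are holomorphic and uniformly bounded near each compact subset of

$$\{(t,\eta)\in\mathbb C^2:\operatorname{Re}\eta>2C_2(\operatorname{Im}t)^2\}.$$

By Montel's theorem, it suffices to identify every subsequential limit $(\mathcal M,\mathcal T)$. Such a limit is real-analytic on $\mathbb R\times(0,\infty)$, and all derivatives converge along the subsequence.

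**Step 2: differential equations.** For $q<p_c$, apply (2.1) to $e^{-h|A|}$ and to $X_k(A)e^{-h|A|}$. Opening a closed edge $(u,v)$ with $u\in K$ and $v\notin K$ replaces $K$ by $K\sqcup K_v$. Translate $u$ to the origin and sum over the position of the old origin. We get

$$(1-q)\,\partial_qM=\sum_{v\sim0}E_q\Big[|K_0|e^{-h|K_0|}\big(1-e^{-h|K_v|}\big);\,0\not\leftrightarrow v\Big],$$

$$(1-q)\,\partial_q\hat\tau=\sum_{v\sim0}E_q\Big[e^{-h|K_0|}\Big(\overline{X_k(K_0)}X_k(K_v)e^{-h|K_v|}-|X_k(K_0)|^2\big(1-e^{-h|K_v|}\big)\Big);\,0\not\leftrightarrow v\Big].$$

Fix $t<0$ and $\eta>0$. Put $q=p_c+t\rho$ and $h=\eta\rho^2$. Consider the four functions

$$\rho^{-1}(1-e^{-h|A|}),\qquad\rho|A|e^{-h|A|},\qquad\rho X_k(A)e^{-h|A|},\qquad\rho^3|X_k(A)|^2e^{-h|A|}.$$

Adding one point to $A$ changes each of them by $O(\rho)$. Translating $A$ by $v$ multiplies the third by $e^{ik\cdot v}=1+o(1)$ and leaves the others unchanged. So they and their complex conjugates are admissible. By (4.6), their means are the real numbers $\mathcal M_\rho$, $\partial_\eta\mathcal M_\rho$, $\mathcal T_\rho$ and $-\partial_\eta\mathcal T_\rho$, respectively.

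Lemma 12 now gives

$$\partial_t\mathcal M=\kappa\,\mathcal M\,\partial_\eta\mathcal M,\qquad\partial_t\mathcal T=\kappa\big(\mathcal T^2+\mathcal M\,\partial_\eta\mathcal T\big)\tag{6.2}$$

for $t<0$. By analyticity, (6.2) holds for all real $t$.

**Step 3: identification.** By (1.1),

$$\mathcal M(0,\eta)=\frac{C_*}4\sqrt{8\eta},\qquad\mathcal T(0,\eta)=\frac{C_*}{D_*^2y+\sqrt{8\eta}}.$$

These data and (6.2) determine every $t$-derivative at $t=0$. Hence there is at most one real-analytic solution.

The pair in (6.1) is real-analytic and has these data. It satisfies

$$\partial_t\mathcal M=\frac{B_*\mathcal M}W,\qquad\partial_\eta\mathcal M=\frac{C_*}W,\qquad\partial_t\mathcal T=-\frac{B_*^2t\,\mathcal T^2}{C_*W},\qquad\partial_\eta\mathcal T=-\frac{4\mathcal T^2}{C_*W}.$$

Since $B_*=\kappa C_*$, it solves (6.2). This proves (6.1).

Finally, take $k=0$ and $t=-1$. By (1.3), $C_*(B_*^2+8\eta)^{-1/2}\le C$ for all $\eta>0$. Hence $B_*>0$. ∎

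**Proof of Theorem 1.** We proved (1.3) in Section 4. For (1.2), take any sequence $(p,h,k)\to(p_c,0,0)$ with $\rho:=|\varepsilon|+\sqrt h+|k|^2>0$. Passing to a subsequence, assume that

$$(\varepsilon/\rho,\ h/\rho^2,\ |k|^2/\rho)\to(t,\eta,y),\qquad|t|+\sqrt\eta+y=1.$$

We must show that

$$\rho\,\hat\tau_{p,h}(k)\to\frac{C_*}{D_*^2y+\sqrt{B_*^2t^2+8\eta}}.$$

If $\eta>0$, this is Proposition 13. If $\eta=0$, then $(|\varepsilon|+|k|^2)/\rho\to1$. Fix $\eta'>0$. By (4.6) and (4.8), eventually

$$0\le\rho\,\hat\tau_{p,h}(k)-\rho\,\hat\tau_{p,\eta'\rho^2}(k)\le C\sqrt{\eta'}.$$

Apply Proposition 13 at $\eta'$, and then let $\eta'\downarrow0$. ∎

**Proof of Corollary 2.** Take $\rho=|\varepsilon|$ and $k=0$ in Proposition 13. For $\eta>0$,

$$|\varepsilon|^{2s-1}m_s(p,\eta\varepsilon^2)=(-\partial_\eta)^{s-1}\mathcal T_\rho(\pm1,\eta)\to4^{s-1}(2s-3)!!\,C_*(B_*^2+8\eta)^{1/2-s}.$$

By Theorem 3, $0\le m_s(p,0)-m_s(p,\eta\varepsilon^2)\le\eta\varepsilon^2m_{s+1}(p,0)\le C_s\eta|\varepsilon|^{1-2s}$. Letting $\eta\downarrow0$ gives the moment asymptotics.

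For $\varepsilon>0$ we similarly have $0\le M(p,\eta\varepsilon^2)-\theta(p)\le C\eta\varepsilon$. So (6.1) gives $\theta(p)/\varepsilon\to C_*B_*/2$. The formula for $M$ then follows from (1.2) and the identity

$$M(p,h)=\theta(p)+\int_0^h\hat\tau_{p,h'}(0)\,dh'.$$

Finally, let $V_p$ be a random vertex with law $\tau_{p,0}/\chi^f(p)$. By (1.2), the characteristic function of $|\varepsilon|^{1/2}V_p$ converges to $B_*/(B_*+D_*^2|k|^2)$. By (4.7), the fourth moments of $|\varepsilon|^{1/2}V_p$ are bounded. Its second moment therefore converges to that of the limit law, which is $2dD_*^2/B_*$. ∎
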